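\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thrm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newcommand{\eq}[2]{\begin{equation}\label{#1}#2\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Test}{C_c^\infty}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\mc}{\mathcal}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bL}{\boldsymbol\Lambda}
\newcommand{\av}[1]{\bigl\llbracket #1\bigr\rrbracket}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\numberwithin{equation}{section}
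\allowdisplaybreaks

\title[Wave kinetics with sprinkled nonlinearity]{The wave kinetic equation for the Schr\"odinger equation with sprinkled nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive a four-wave kinetic equation from the one-dimensional cubic Schr\"odinger equation with nonlinearity concentrated on a dilute Poisson process on a ring. The derivation holds throughout the lifespan of the kinetic solution.
\end{abstract}

\maketitle

\section{Introduction}

We study random waves governed by the equation
\begin{equation}\label{NLS}\tag{NLS$_\mu$}
i\psi_t=-\psi_{xx}+2\lambda|\psi|^2\psi\,d\mu,\qquad \psi(t,x+N)=e^{i\alpha}\psi(t,x),
\end{equation}
where $0<\lambda\le1$ and
\[
d\mu=\sum_{j=1}^n\sum_{m\in\Z}\delta\bigl(x-N(x_j+m)\bigr),\qquad 0\le x_1<\dots<x_n<1.
\]
Thus $\psi$ lives on a ring of length $N$, threaded by a flux $\alpha$, and interacts with itself only at $n$ points, which we call atoms.

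Harrop-Griffiths, Killip, and Vi\c san \cite{HKV} introduced this equation on the line, with the atoms sprinkled according to a Poisson process, and proved that it is globally well-posed. One of their motivations was to understand the effective equation that such a medium produces. When the atoms are much closer together than a wavelength, Harrop-Griffiths and Ntekoume \cite{HN} showed that the answer is the usual cubic NLS, which is reversible and completely integrable.

Here we treat the opposite regime, in which the atoms are many wavelengths apart. The effective equation then turns out to be irreversible. It is the wave kinetic equation
\begin{equation}\label{WKE}\tag{WKE}
\p_sf=\int_{\R^3}\bigl(f_1f_2f_3-ff_2f_3+ff_1f_3-ff_1f_2\bigr)\,\delta(k_1^2-k_2^2+k_3^2-k^2)\,dk_1\,dk_2\,dk_3,
\end{equation}
where $f=f(s,k)$ and $f_i=f(s,k_i)$. For the homogeneous cubic NLS in one dimension, conservation of momentum forces the collision integral to vanish identically. The atoms absorb momentum, and \eqref{WKE} is not trivial: for example, it immediately enlarges the support of any nonzero compactly supported spectrum.

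Let $\mc X$ be the cone of even continuous functions $f\ge0$ with finite norm $\sup\<k\>^8f(k)$. Equation \eqref{WKE} is locally well-posed in $\mc X$; see Section~\ref{s:prelim}. For $k\in(\alpha+2\pi\Z)/N$, write $\widehat\psi(k)=N^{-1/2}\int_0^Ne^{-ikx}\psi\,dx$. Given $f_0\in\mc X$, our initial data is
\eq{data}{\widehat\psi_0(k)=\sqrt{f_0(k)}\,\xi_k,}
where the $\xi_k$ are independent standard complex Gaussians. The symbol $\E$ denotes expectation over these variables only; the atoms are frozen.

\begin{thrm}\label{t:main}
Let $\alpha\notin\pi\Z$, and suppose that the gaps $x_2-x_1,\dots,1+x_1-x_n$ are rationally independent. (This holds for almost every nonempty sample of a homogeneous Poisson process on $[0,1)$.) Let $f\in C([0,T];\mc X)$ solve \eqref{WKE} with $f(0)=f_0$, let $\psi$ solve \eqref{NLS} with data \eqref{data}, and set
\[
T_{\rm kin}=\frac{\pi^2N}{2n\lambda^2}.
\]
Then, for every bounded continuous function $\phi$,
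\[
\lim_{\lambda\to0}\ \limsup_{N\to\infty}\ \sup_{0\le s\le T}\ \E\,\biggl|\frac{2\pi}N\sum_k\phi(k^2)\,|\widehat\psi(sT_{\rm kin},k)|^2-\int_\R\phi(k^2)f(s,k)\,dk\biggr|=0 .
\]
\end{thrm}

Neither $T$ nor $f_0$ is assumed small. The equation contains no noise, frequency cutoff, or renormalization. Moreover, the conclusion concerns the spectrum of a typical solution, and not only its mean.

The function $\sqrt{\lambda N/L}\,\psi(N^2t/L^2,Nx/L)$ solves the equation of \cite{HKV}, with $\lambda=1$, on a ring of length $L$. Thus Theorem~\ref{t:main} also describes large, high-frequency solutions for a fixed sample of the unit-intensity Poisson process on such a ring.

We should be clear about what is not proved. The limits are iterated. They may be taken jointly if $N$ grows fast enough as $\lambda\to0$, but we obtain no rate, and we do not treat the infinite line. Some hypothesis like $\alpha\notin\pi\Z$ is necessary: if $n=1$ and $\alpha=0$, then half of the eigenfunctions vanish at the atom and never feel it.

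\subsection{Outline of the proof}
We construct an approximate solution whose error is arbitrarily small \emph{at fixed $\lambda$}. There are four ingredients.

The first is a deterministic stability theorem, Proposition~\ref{p:stab}, for solutions of mass $O(N)$ over times $O(N)$. It contains a free parameter $\gamma$. Errors are amplified by $e^{2\gamma t/N}$, and in return the approximate solution need only be bounded by a power of $\gamma$. Its excursions above this level will have probability $\lesssim\exp(-c\gamma^{8/7})$, which beats the amplification for any fixed value of $t/N$.

Next, in Section~\ref{s:atom}, we solve the scattering problem for a stationary Gaussian wave incident on one atom. The scattered wave consists of a coherent part, which is linear in the incident wave, and an incoherent part. As $\lambda\to0$, these produce the loss and gain terms of \eqref{WKE}. Slow waves are strongly reflected however small $\lambda$ may be, so we argue by monotonicity and the Gaussian Poincar\'e inequality instead of expanding in $\lambda$.

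The incoherent wave is not Gaussian. In Section~\ref{s:gauss}, we show that dispersion makes it Gaussian before it reaches the next atom. The covariance is then determined by a model of interfering rays. In Section~\ref{s:rays}, we show that this model follows \eqref{WKE} over the $O(\lambda^{-2})$ revolutions that make up the kinetic time. The pieces are assembled in Section~\ref{s:proof}.

\subsection{Summary of existing literature}
Point nonlinearities are reviewed in \cite{T}; for well-posedness on a ring, see \cite{LR}. The paper \cite{HKV2} proves large-data scattering for a single atom on the line, using a sign property of the Schr\"odinger kernel at the origin. Our monotonicity arguments apply the same property to differences of solutions.

For the homogeneous cubic NLS in dimensions $d\ge3$, the wave kinetic equation was derived by Deng and Hani, first for a small multiple of the kinetic time \cite{DH} and then for the full lifespan \cite{DH2}. Their proofs are diagrammatic and allow the coupling to be a power of the box size, which ours does not. One-dimensional models are studied in \cite{V,VW,Lu}. The rigorous result closest to ours is that of Dubach, Germain, and Harrop-Griffiths \cite{DGH}, who replace the Laplacian by a random matrix and find a kinetic equation without momentum conservation. To our knowledge, these last four works all stop short of the kinetic time. Formal kinetic theories for disordered media appear in \cite{NST} and, for nonlinear point scatterers, in \cite{WG}.

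Several of our tools are borrowed. The stability proof uses the relative energy method, and it balances tails against growth in the manner of Yudovich. Gaussianity comes from the fourth moment theorem \cite{NP,PT}, combined with tensor norms of the kind used in \cite{DNY}. The principle that a delocalized linear map turns the nonlinear part of a Gaussian field into fresh Gaussian noise is familiar from approximate message passing; see \cite{DLS,GJKP}.

\section{Preliminaries}\label{s:prelim}

All constants may depend on $\alpha$ and the points $x_j$. We write $\ell_0$ for the smallest gap and $\tau=t/N$ for the slow time. We set $D=i\p_t$, so that $b(D)e^{-i\omega t}=b(\omega)e^{-i\omega t}$, and put $k=\sqrt\omega$ when $\omega>0$. The symbol of $P_{\le K}=1-P_{>K}$ is a smooth even bump that equals $1$ for $|\omega|\le K$ and vanishes for $|\omega|\ge2K$. The norm of $L^p(d\mathbb P)$ is denoted $\|\cdot\|_p$, and $X^\pm$ stands for either $X$ or $\bar X$.

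The spectral density $\rho[X]$ of a stationary process is defined by
\[
\operatorname{Cov}\bigl(X(t),X(0)\bigr)=\int e^{-i\omega t}\rho[X](\omega)\,\tfrac{d\omega}{2\pi}.
\]
For jointly stationary processes, $\rho[\,\cdot\,]^{1/2}$ obeys the triangle inequality pointwise. Convolutions in $\omega$ are taken with respect to $\frac{d\omega}{2\pi}$, and $\check\sigma(\omega)=\sigma(-\omega)$.

Let $\nu(\omega)=\omega^{-1/2}1_{\omega>0}$ and define
\begin{gather*}
\fb[\sigma]=\sigma*\sigma*\check\sigma,\qquad \fa[\sigma]=2\,\sigma*\check\sigma*\nu-\sigma*\sigma*\check\nu,\\
\|\sigma\|_*=\sup_{a\in\Z}\,\<a\>^2\|\sigma\|_{L^{3/2}(a,a+1)}.
\end{gather*}
With $\sigma(\omega)=\nu(\omega)f(\sqrt\omega)$, equation \eqref{WKE} reads
\eq{WKE2}{\p_sf=4\pi^2\bigl(\fb[\sigma]-\fa[\sigma]f\bigr).}
We decompose into unit intervals and use Young's inequality for three factors in $L^{3/2}$. This shows that $\fa$ and $\fb$ are continuous functions and that, if $\|\sigma\|_*,\|\sigma'\|_*\le M$,
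\eq{lip}{\bigl|\fa[\sigma]-\fa[\sigma']\bigr|+\<\omega\>^2\bigl|\fb[\sigma]-\fb[\sigma']\bigr|\lesssim_M\|\sigma-\sigma'\|_*.}
As one of the three frequencies in $\fb$ has size at least $|\omega|/3$, we also have
\eq{tameb}{0\le\sigma\le A\nu\<\omega\>^{-4}\quad\Longrightarrow\quad\fb[\sigma]\lesssim A\|\sigma\|_*^2\<\omega\>^{-4}.}
The multilinear forms of these bounds give local well-posedness in $\mc X$: one iterates the linear equation obtained by freezing $\sigma$ in \eqref{WKE2}, which preserves positivity. By the symmetry $(k,k_2)\leftrightarrow(k_1,k_3)$, the mass $\int f\,dk$ is conserved.

We write $F(q)=|q|^2q$. Its derivative $F'(q)w=2|q|^2w+q^2\bar w$ is symmetric for the real inner product and satisfies
\eq{mono}{\Re\bigl[e^{i\pi/4}\,\bar w\,F'(q)w\bigr]\ge(\sqrt2-1)|q|^2|w|^2.}
Integrating along a segment gives
\eq{mono2}{\Re\bigl[e^{i\pi/4}\,\bar w\,\bigl(F(y+w)-F(y)\bigr)\bigr]\gtrsim(|y|+|w|)^2|w|^2.}

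Now consider the linear equation on the ring with sources $h=(h_j)$,
\eq{lin}{i\Psi_t=-\Psi_{xx}+2\lambda\sum_jh_j(t)\,\delta(x-Nx_j).}
Its traces $y_j(t)=\Psi(t,Nx_j)$ satisfy
\eq{mass}{\p_t\|\Psi\|_{L^2}^2=4\lambda\Im(h\cdot\bar y).}
For $\Im z\ge0$, let $\Lambda(z)=-i\sqrt z$. We use the same letter for the causal operator $\Lambda(D)=e^{-i\pi/4}\p_t^{1/2}$. If $u^0$ denotes the traces of the free evolution of $\Psi(0)$, the Laplace transform and the method of images give
\eq{images}{y-u^0=-\lambda\Lambda^{-1}(1+\mc P)h,\qquad(\mc Pv)_j=\!\!\sum_{(l,m)\ne(j,0)}\!\!e^{i\alpha m}e^{-N|x_j-x_l-m|\Lambda}v_l.}
Equivalently, $\bL(y-u^0)=-\lambda h$, where $\bL=\Lambda(1+\mc P)^{-1}$. The symbol $2\bL(z)$ is the Dirichlet-to-Neumann matrix: if $-W''=zW$ between the atoms and $W(Nx_j)=w_j$, then $W'$ jumps by $-2(\bL w)_j$ at $Nx_j$.

\begin{lem}\label{l:DN}
Let $\gamma\ge1$ and $z=\omega+i\gamma/N$, with $N$ large. Then $|\bL(z)|\lesssim\<\omega\>$ and, for $W$ as above,
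\eq{coercive}{c|z|^{1/2}|w|^2\le\Re\bigl[e^{i\pi/4}\bL(z)w\cdot\bar w\bigr]+\tfrac C{\gamma N}\|W'\|_{L^2}^2.}
The constants do not depend on $\gamma$.
\end{lem}

\begin{proof}
Put $\kappa=\sqrt z$, so that $2\Re\kappa\Im\kappa=\gamma/N$. On a gap $[0,L]$, write $W=ae^{i\kappa x}+be^{i\kappa(L-x)}$ and set $\vartheta=|e^{i\kappa L}|$. Then $1-\vartheta\gtrsim\<\kappa\>^{-1}$ and so $|a|+|b|\lesssim\<\kappa\>|w|$. This proves the first claim.

The contribution of the gap to $2\bL w\cdot\bar w$ is
\[
\bigl[W'\overline W\bigr]_0^L=-i\kappa\,(|a|^2+|b|^2)\bigl(1+O(\vartheta)\bigr).
\]
As $|\arg(-ie^{i\pi/4}\kappa)|\le\frac\pi4$, this suffices when $\vartheta$ is small. Otherwise, $\Im\kappa\lesssim1/N$ and hence $\Re\kappa\gtrsim\gamma$. The two exponentials are then almost orthogonal, and
\[
\tfrac1{\gamma N}\int_0^L|W'|^2\,dx\gtrsim\tfrac{|\kappa|^2}\gamma(|a|^2+|b|^2)\gtrsim|\kappa|(|a|^2+|b|^2).\qedhere
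\]
\end{proof}

Almost surely, $\psi_0\in H^3$. Galerkin approximation produces a global solution $\psi\in L^\infty_tH^1_x$ of \eqref{NLS}. Its traces $q_j$ are bounded and continuous, it conserves mass, and
\eq{energy}{\|\psi_x(t)\|_{L^2}^2+\lambda\sum_j|q_j(t)|^4\le\|\psi_x(0)\|_{L^2}^2+\lambda\sum_j|q_j(0)|^4.}
This solution is unique. Indeed, $|\bL(z)^{-1}|\lesssim N^{-1}\sum_k|k^2-z|^{-1}\to0$ as $\Im z\to\infty$, uniformly in $\Re z$, so one may estimate the difference of two solutions of $\bL(q-u^0)=-\lambda F(q)$ in an exponentially weighted $L^2_t$ space.

\section{Deterministic stability}\label{s:stab}

In this section, constants may depend on $\lambda$ but not on $\gamma$ or $N$. We write
\[
\av a=\frac1N\sum_j\int_0^\infty e^{-2\gamma t/N}a_j(t)\,dt,\qquad\Xi(y)=\gamma^{-2/3}|y|+\gamma^{-4/3}|y_t|.
\]

\begin{prop}\label{p:stab}
There is a constant $c_0>0$ such that the following holds for $\gamma$ large and $N\ge N_0(\gamma)$. Suppose that $y-u^0$ is smooth and vanishes near $t=0$, and that $\av{|\p_t^i(y-u^0)|^p}<\infty$ for all $i$ and $p$. Set
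\[
h=-\lambda^{-1}\bL(y-u^0),\qquad r=F(y)-h,
\]
and let $\Psi$ solve \eqref{lin} with $\Psi(0)=\psi_0$. Then, for all $t\ge0$,
\[
e^{-2\gamma t/N}\tfrac1N\|\psi(t)-\Psi(t)\|_{L^2}^2\lesssim\av{(\Xi(y)-c_0)_+^4}+\av{|r|^{4/3}+|r_t|^{4/3}}.
\]
\end{prop}

\begin{proof}
Let $W=\psi-\Psi$, $w=q-y$, and $G=F(q)-F(y)$, so that $\bL w=-\lambda(G+r)$. We split $w=w_\flat+w_\sharp$, where $w_\flat=(1+\p_t)^{-1}w$ and $w_\sharp=\p_tw_\flat$. Our control quantity is
\[
X=\av{|w_\sharp|^2+(|y|+|w|)^2|w|^2},
\]
which is finite because $q$ is bounded. Note that $\av{|w_\sharp|^4}\lesssim\av{|w|^4}\le X$. The symbol of $w\mapsto w_\sharp$ is $O(|z|^{1/4})$, so \eqref{coercive}, Plancherel's theorem, and \eqref{mono2} give
\eq{X1}{X\lesssim\av{|r||w|}+\frac1{\gamma N^2}\int_0^\infty e^{-2\gamma t/N}\|W_x\|_{L^2}^2\,dt.}

We bound the last term by a relative energy estimate. Differentiating the identity $\Re\<\psi_x,\Psi_x\>=\Re\<\psi,i\Psi_t\>-2\lambda\Re(h\cdot\bar q)$ yields
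\[
\p_t\Re\<\psi_x,\Psi_x\>=-2\lambda\Re\bigl(F(q)\cdot\bar y_t+h\cdot\bar q_t\bigr).
\]
Together with \eqref{energy} and $\p_t\|\Psi_x\|_{L^2}^2=-4\lambda\Re(h\cdot\bar y_t)$, this gives
\eq{rel}{\|W_x(t)\|_{L^2}^2\le-4\lambda\int_0^t\Re\bigl[(G+r)\cdot\bar w_t\bigr]\,dt'.}
Here $\Re(F(q_j)\p_t\bar q_j)$ is read as $\frac14\p_t|q_j|^4$. Every other occurrence of $q_t$, here and below, is multiplied by a $C^1$ function and is defined by integration by parts.

Working at one atom, put $y_\flat=y+w_\flat$ and
\[
Q=\tfrac14|q|^4-\tfrac14|y_\flat|^4-\Re\bigl(F(y)\bar w_\sharp\bigr)+\Re(r\bar w).
\]
Since $q=y_\flat+w_\sharp$ and $w_t=w_\sharp+\p_tw_\sharp$, we have $\Re[(G+r)\bar w_t]=\p_tQ+\mc E$, where
\begin{align*}
\mc E=\Re\Bigl[G\bar w_\sharp&-\bigl(F(q)-F(y_\flat)-F'(y_\flat)w_\sharp\bigr)\p_t\bar y_\flat\\
&-\bar w_\sharp\,\p_t\bigl(F(y_\flat)-F(y)\bigr)-r_t\bar w\Bigr].
\end{align*}
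Moreover, $Q(0)=0$ and, with $m=|w|+|w_\sharp|$,
\[
|Q|+|\mc E|\lesssim(|y|+m)m\cdot(|y|+|y_t|+m)|w_\sharp|+(|r|+|r_t|)|w|.
\]
Set $Y=\av{\Xi(y)^2|w_\sharp|^2}$. Inserting \eqref{rel} into \eqref{X1} and using H\"older's inequality,
\[
X\lesssim\gamma^{-2}\bigl(X^{\frac12}+\gamma^{\frac23}Y^{\frac12}\bigr)\bigl(X^{\frac12}+\gamma^{\frac43}Y^{\frac12}\bigr)+\av{|r|^{4/3}+|r_t|^{4/3}}^{\frac34}X^{\frac14}.
\]
For large $\gamma$, this gives $X\lesssim Y+\av{|r|^{4/3}+|r_t|^{4/3}}$. On the other hand,
\[
Y\lesssim c_0^2X+\av{(\Xi(y)-c_0)_+^4}^{\frac12}X^{\frac12}.
\]
Taking $c_0$ small, we see that $X$ obeys the claimed bound. The proposition follows by applying \eqref{mass} to $W$, because $\av{|G||w|}\lesssim X$.
\end{proof}

\section{Scattering by a single atom}\label{s:atom}

By \eqref{images}, a wave $u$ incident on an isolated atom produces a scattered wave $v$ with $\Lambda v+\lambda F(u+v)=0$. In this section, $u$ is a stationary, circularly symmetric Gaussian process. We assume that its density $\sigma\in\Test(0,\infty)$ is \emph{admissible}, meaning that
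\eq{adm}{0\le\sigma\le A\nu\<\omega\>^{-4},\qquad\|\sigma\|_*\le M,\qquad\int\sigma\,d\omega\ge M^{-1},}
where $1\le A\le A_1$. Implicit constants may depend on $M$; dependence on $A_1$ is always displayed. We write $o(1)$ for quantities that vanish as $\lambda\to0$, uniformly over admissible $\sigma$.

We will approximate the scattered wave by a \emph{rule of band $\Omega$}. By this we mean a finite expression
\eq{rule}{v=\tfrac12(S-1)(D)u+\sum_\iota b_\iota(D)\,\wick{\prod_i\bigl(c_{\iota i}(D)u\bigr)^\pm},}
in which each Wick product has degree at least three and contains one more unconjugated than conjugated factor. The multipliers $S-1$, $b_\iota$, $c_{\iota i}$ belong to $\Test(\R)$. The first two are supported in $\{\Omega^{-1}\le|\omega|\le\Omega\}$, and $S=1$ for $\omega<0$. For $\omega>0$, let $\beta(\omega)$ be $4k$ times the spectral density of the sum over $\iota$. Finally, set
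\[
e_\lambda(k)=\frac{\lambda^2k}{k^2+\lambda^2},
\]
and let $T_R$ be the nearest-point projection of $\C$ onto the disk of radius $R$.

\begin{prop}\label{p:atom}
Fix $M$, $A_1$, $\eta>0$, and a compact interval $I\subset(0,\infty)$. For each sufficiently small $\lambda$ and each $0<\eps\le1$, there is an $\Omega$ with the following property. For every admissible $\sigma$, there are a rule of band $\Omega$, a number $R$, and a mollifier $\varrho\in\Test(\R)$ such that, with $\tilde v=\varrho*T_R(v)$:
\begin{enumerate}
\item[(i)] $|S|^2\le1+Ce_\lambda$ and $\beta\le CA\<\omega\>^{-4}e_\lambda$ for all $\omega>0$, where $C=C(M)$.
\item[(ii)] On $I$, we have $|S-1|\lesssim_I\lambda$ and
\[
\bigl||S|^2-1+\tfrac{8\lambda^2}k\fa[\sigma]\bigr|+\bigl|\beta-\tfrac{8\lambda^2}k\fb[\sigma]\bigr|\le\eta\lambda^2.
\]
\item[(iii)] $\sum_{i\le2}\|\p_t^i(\tilde v-v)\|_2+\sum_{i\le1}\|\p_t^i(\Lambda v+\lambda F(u+\tilde v))\|_2\le\eps$.
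\item[(iv)] $\|\tilde v\|_6+\|\tilde v_t\|_6\lesssim1$ and, for some $c=c(\lambda,M)>0$ and all $\gamma\ge1$,
\[
\E\bigl(\Xi(\tilde v)-\tfrac{c_0}2\bigr)_+^4\lesssim_\lambda\eps+\exp(-c\gamma^{8/7}).
\]
\end{enumerate}
\end{prop}

We first solve a slightly damped problem exactly. Let $0<\delta\le\min\{\lambda^3,\inf\supp\sigma\}$; all estimates will be uniform in $\delta$. Put $\Lambda_\delta=\Lambda(D+i\delta)$ and $\|H\|_\pm=\||\Lambda_\delta|^{\pm1/2}H\|_{L^2(\R)}$. By dyadic decomposition,
\eq{kernel}{\text{the kernel of $\Lambda_\delta^{-1}P_{>K}$ has $L^1$ norm $\lesssim K^{-1/2}$.}}

\begin{lem}\label{l:exist}
There is a functional $v^*$ of $u$, commuting with time translations and phase rotations, such that $q=u+v^*$ satisfies $\Lambda_\delta v^*+\lambda F(q)=0$. For $p\ge2$ and $K\ge1$,
\eq{mom}{\|q\|_p\lesssim p^{\frac12},\qquad\|v^*_t\|_p\lesssim p^{\frac76},\qquad\|P_{>K}v_t^*\|_p\lesssim K^{-\frac12}p^{\frac32}.}
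The Malliavin derivative of $q$ in a Cameron--Martin direction $\dot u$ is $\dot q=\mc R\Lambda_\delta\dot u$. Here $\mc R=(\Lambda_\delta+\lambda F'(q))^{-1}$ is real-linear, and both it and its adjoint satisfy
\eq{res}{\|\mc RH\|_+\lesssim\|H\|_-,\qquad\|\mc RF'(q)H\|_+\lesssim\lambda^{-\frac12}\|qH\|_{L^2}.}
\end{lem}

\begin{proof}
The symbol of $\mc A=e^{i\pi/4}\Lambda_\delta=(\delta+\p_t)^{1/2}$ has argument in $[-\frac\pi4,\frac\pi4]$. By \eqref{mono}, the real quadratic form of $e^{i\pi/4}(\Lambda_\delta+\lambda F'(q))$ is therefore comparable to $\|w\|_+^2+\lambda\|qw\|_{L^2}^2$. The Lax--Milgram lemma defines $\mc R$ and gives \eqref{res}. For the adjoint, use $e^{-i\pi/4}$.

To construct $v^*$, we first replace $F$ by $F_L(q)=\chi(|q|^2)q$. Here $\chi$ is smooth, bounded, concave, and nondecreasing, with $\chi(x)=x$ for $x\le L$. Then $|F_L'|\le3\chi$, and \eqref{mono} holds with $\chi$ in place of $|q|^2$. Hence, for $m$ large,
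\eq{contr}{\bigl|mw-\lambda e^{i\pi/4}F_L'(q)w\bigr|\le(m-c\lambda\chi)|w|.}
Now $-\mc A$ generates a semigroup of positive convolution operators (a killed subordinator), and $(m+\mc A)^{-1}$ has a positive kernel of mass $(m+\sqrt\delta)^{-1}$. Thus
\[
v\mapsto(m+\mc A)^{-1}\bigl[mv-\lambda e^{i\pi/4}F_L(u+v)\bigr]
\]
is a contraction on stationary processes in every $L^p(d\mathbb P)$. Let $v$ be its fixed point. By \eqref{contr}, the iteration preserves a bound $\|\dot v\|_{L^\infty}\le C\|\dot u\|_{L^\infty}$, with $C$ absolute. It also keeps $\dot v$ bounded in $L^2(\R)$. Testing the linearized equation then gives $\|\dot q\|_+^2+\lambda\int\chi|\dot q|^2\lesssim\|\dot u\|_+^2$.

Positivity of the semigroup also implies that $\Re\E[|v|^{p-2}\bar v\,\mc Av]\ge\sqrt\delta\,\E|v|^p$. Using the equation, we get $\E\chi|v|^p\le\sqrt2\,\E\chi|v|^{p-1}|u|$, and so $\E\chi|q|^p\le C^p\,\E\chi|u|^p$. Splitting according to whether $|q|\le2C|u|$ gives $\|q\|_p\lesssim\sqrt p$, uniformly in $L$. The case $p=2$ of the same inequality, applied to differences, shows that $v$ is Cauchy as $L\to\infty$. Its limit $v^*$ solves the equation. The bounds on $\dot v$ and $\dot q$ pass to the limit by weak compactness, and differentiating the equation identifies $\dot q$ as $\mc R\Lambda_\delta\dot u$.

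Finally, we apply the $L^p$ argument to the increment $\Delta v^*=v^*(h)-v^*(0)$. With $\varpi=|q(h)|^2+|q(0)|^2$, it gives $\E\varpi|\Delta q|^p\le C^p\,\E\varpi|\Delta u|^p$. Therefore
\[
\E|\Delta F(q)|^p\le C^p\bigl(\E\varpi|\Delta q|^{2p}\bigr)^{\frac12}\bigl(\E\varpi^{2p-1}\bigr)^{\frac12}\le\bigl(C|h|p^{\frac32}\bigr)^p.
\]
By \eqref{kernel}, this proves the last bound in \eqref{mom}. The middle one follows by adding $\|P_{\le K}v_t^*\|_p\lesssim Kp^{1/2}$ and taking $K=p^{2/3}$.
\end{proof}

Next, we need pointwise bounds on spectral densities. A \emph{monomial} of degree $d$ is a process $Y(t)=\prod_{i=1}^dq^\pm(t+h_i)$.

\begin{lem}\label{l:spec}
Uniformly in the shifts $h_i$, every monomial satisfies
\eq{low}{\rho[Y]\lesssim_{A_1,d}\begin{cases}1+|\omega|^{-1/2}&\text{if $d$ is odd,}\\1+\log_+(1/|\omega|)&\text{if $d$ is even,}\end{cases}}
as well as
\eq{high}{\rho[Y]\lesssim_{A_1,d}|\omega|^{-17/4}\quad\text{for $|\omega|\ge1$.}}
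\end{lem}

\begin{proof}
On the unit ball of the Cameron--Martin space, $\|\sigma(D)^{-1/2}\dot u\|_{L^2}\lesssim1$. Hence
\eq{CM}{\|\dot u\|_+^2+\|\dot q\|_+^2\lesssim A.}
For a random function $H$, let $\mc T(H)=\E\sup|\Re\<H,\dot q\>|^2$, with the supremum over this ball. Thus $\mc T(H)\lesssim A\,\E\|H\|_-^2$. For the rest of this proof, constants may depend on $A_1$ and $d$.

Given a Schwartz function $\varphi$, the derivative of $\Re\<\varphi,Y\>$ is $\Re\<H,\dot q\>$, where $H$ is a sum of $d$ terms of the form
\eq{form}{\varphi^\pm(\cdot-h)\,Y'}
and each $Y'$ is a monomial of degree $d-1$. The Gaussian Poincar\'e inequality bounds the variance of $\Re\<\varphi,Y\>$ by $\mc T(H)$. As $\varphi$ is arbitrary, it follows that
\[
\rho[Y](\omega)\lesssim\sum_{Y',\pm}\Bigl[|\omega|^{-\frac12}|\E Y'|^2+\int|\omega'\pm\omega|^{-\frac12}\rho[Y'](\omega')\,d\omega'\Bigr].
\]
Monomials of odd degree have mean zero, and $\int\rho[Y']\lesssim1$. So \eqref{low} follows by induction on $d$.

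Toward \eqref{high}, let $\{\Pi_a\}_{a\in\Z}$ be a smooth decomposition into unit frequency bands. For $b>1$, the property that $\|\Pi_aX\|_p\lesssim_p\<a\>^{-b}$ for all $p<\infty$ is preserved by products. It holds for $u$ with $b=\frac94$ and, by \eqref{mom}, for $q$ with $b=\frac32$. Each use of the equation improves the exponent of $v^*$ by $\frac12$. So every monomial has this property with $b=\frac94$, whence
\eq{unit}{\int_a^{a+1}\rho[Y]\,d\omega\lesssim\<a\>^{-9/2}.}

Now suppose that, for some $0\le b<\frac92$, all monomials satisfy $\rho[Y]\lesssim|\omega|^{-b}$ for $|\omega|\ge1$. This is true for $b=0$. Take $\varphi$ with frequencies $|\omega|\simeq L\gg1$ and $\|\varphi\|_{L^2}=1$, and put $K=L^{1/2}$. As $\dot q=\dot u-\lambda\Lambda_\delta^{-1}F'(q)\dot q$,
\[
\Re\<H,\dot q\>=\Re\<P_{\le K}H,\dot q\>+\Re\<P_{>K}H,\dot u\>-\lambda\Re\bigl\<F'(q)(\Lambda_\delta^{-1})^*P_{>K}H,\dot q\bigr\>.
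\]
Let $H$ have the form \eqref{form}, with $Y'$ of any degree. By \eqref{unit}, the contribution of the second term to $\mc T(H)$ is $\lesssim L^{-9/2}$. For any $0<\kappa\le1$, that of the first is
\[
\lesssim\sup_{|\omega|\simeq L}\int_{|\omega'|\le2K}\frac{\rho[Y'](\omega'+\omega)}{|\omega'|^{1/2}}\,d\omega'\lesssim\bigl(K^{\frac12}+\kappa^{-\frac12}\bigr)L^{-\frac92}+\kappa^{\frac12}L^{-b}.
\]
By \eqref{kernel}, the function in the third term is a superposition of functions \eqref{form}, with total weight $\lesssim K^{-1/2}$. We repeat the decomposition nine times and then use \eqref{low} to bound the remainder by $K^{-9}$. Optimizing in $\kappa$, we find that $b$ may be replaced by $\min\{\frac{17}4,\frac b2+\frac94\}$. Finitely many such improvements give \eqref{high}.
\end{proof}

Write $q=g(D)u+v^\perp$, where the first term is the projection onto the first Wiener chaos. Then $v^\perp=-\lambda\Lambda_\delta^{-1}F^\perp$, where $F^\perp$ is the projection of $F(q)$ onto the higher chaoses. Set $V=2\E|q|^2$ and $R_0=(\Lambda_\delta+\lambda V)^{-1}$.

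\begin{lem}\label{l:resp}
For small $\lambda$, we have $V\simeq1$, and we may take
\eq{gformula}{2g-1=(\Lambda_\delta-\lambda V)R_0+2\lambda^2\Lambda_\delta R_0^2\,\Theta\quad\text{with}\quad|\Theta|\lesssim1.}
Moreover, $k\rho[v^\perp]\lesssim A\<\omega\>^{-4}e_\lambda$ for $\omega>0$. Uniformly on compact subsets of $(0,\infty)$,
\eq{limits}{\Im\Theta=2\fa[\sigma]+o(1)\qquad\text{and}\qquad\rho\bigl[F^\perp-\wick{|u|^2u}\bigr]=o(1).}
\end{lem}

\begin{proof}
By \eqref{low} and the equation, $\E|v^*|^2\lesssim_{A_1}\kappa^{1/2}+\lambda^2/\kappa$ for all $0<\kappa\le1$. So $\|v^*\|_p=o(1)$ for each $p$, and $V\simeq1$. It follows that $\rho[|q|^2]$ and $\rho[q^2]$ differ from $\sigma*\check\sigma$ and $2\sigma*\sigma$ by $o(1)$ in $L^1$. By \eqref{low}, the same is true in $L^3$.

Let $B=F'(q)-V$, which has mean zero. Since $|\omega|^{-1/2}\in L^{3/2}+L^\infty$, we obtain
\eq{B}{\E\|B\varphi\|_-^2\lesssim\|\varphi\|_{L^2}^2}
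for small $\lambda$, with a constant that is independent of $A_1$. Hence $\Theta=\E[B\mc RB]$ is bounded on $L^2(\R)$. It commutes with translations and phase rotations, so it is a Fourier multiplier. The resolvent identity gives $\E\mc R=R_0+\lambda^2R_0^2\Theta$. As $g(D)\dot u=\E\dot q$, this proves \eqref{gformula}.

The derivative of $q-R_0\Lambda_\delta u$ is $-\lambda R_0B\dot q$. So the Poincar\'e inequality, \eqref{CM}, and \eqref{B} give
\eq{perp}{\rho[v^\perp]\le\rho[q-R_0\Lambda_\delta u]\lesssim A\lambda^2|R_0|^2\lesssim\frac{A\lambda^2}{|\omega|+\lambda^2}.}

Now let the frequencies of $\varphi$ lie in a fixed compact subset of $(0,\infty)$, and let $H$ be $B\varphi$ or $F'(q)\varphi$. We estimate $P_{\le\kappa}H$ by \eqref{low}. For $P_{>\kappa}H$, we use the identity $\mc R-\Lambda_\delta^{-1}=-\lambda\mc RF'(q)\Lambda_\delta^{-1}$ together with \eqref{res} and \eqref{kernel}. With $\kappa=\sqrt\lambda$, this gives
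\eq{free}{\E\|(\mc R-\Lambda_\delta^{-1})H\|_+^2\lesssim_{A_1}\bigl(\kappa^{\frac12}+\tfrac\lambda\kappa\bigr)\|\varphi\|_{L^2}^2=o(1)\|\varphi\|_{L^2}^2.}
The same holds for the adjoint. Consequently, up to $o(1)$, the multiplier $\Theta$ equals
\[
\E[B\Lambda_\delta^{-1}B]=\int\Bigl[4\rho[|q|^2](\omega')\,\Lambda_\delta^{-1}(\omega-\omega')+\rho[q^2](\omega')\,\overline{\Lambda_\delta^{-1}(\omega'-\omega)}\Bigr]\tfrac{d\omega'}{2\pi}.
\]
As $\Lambda_\delta^{-1}\to\Lambda^{-1}$ in $L^{3/2}+L^\infty$ and $\Im\Lambda^{-1}=\nu$, we obtain the first part of \eqref{limits}.

The derivative of $\Re\<\varphi,F(q)-F(u)\>$ is
\[
\Re\bigl\<(F'(q)-F'(u))\varphi,\dot u\bigr\>+\Re\bigl\<(\mc R-\Lambda_\delta^{-1})^*F'(q)\varphi,\Lambda_\delta\dot u\bigr\>.
\]
The coefficients of $F'(q)-F'(u)$ have means $o(1)$ and spectral densities that are $o(1)$ in $L^1\cap L^3$. Together with \eqref{free} and the Poincar\'e inequality, this gives $\rho[F(q)-F(u)]=o(1)$ on compact sets. Projecting onto the higher chaoses proves the rest of \eqref{limits}.

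It remains to insert the factor $\<\omega\>^{-4}$ in \eqref{perp} when $\omega\ge1$. For $\omega\ge K(A_1)$, this follows from \eqref{high}. For $1\le\omega\le K(A_1)$, it follows from \eqref{limits} and \eqref{tameb}, since $\rho[\wick{|u|^2u}]=2\fb[\sigma]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:atom}]
Let $\chi(D)=P_{\le\Omega/2}-P_{\le1/\Omega}$, which is bounded on stationary processes in $L^p(d\mathbb P)$, uniformly in $\Omega$. By \eqref{mom} and Lemma~\ref{l:spec}, as $\Omega\to\infty$,
\[
\sum_{i\le1}\|\p_t^i(1-\chi(D))v^*\|_6+\|\p_t^i(1-\chi(D))F(q)\|_2\to0,
\]
uniformly in $\sigma$ and $\delta$. We fix $\Omega$ large. We then take $\delta\le1/\Omega$ so small that $\chi\cdot(\Lambda-\Lambda_\delta)$ is uniformly small, next $\varrho$ close to a delta function, and finally $R$ large. In this way, (iii) holds with room to spare if $v$ is replaced by $\chi(D)v^*$. So does (iv), because $\tilde v$ and $\tilde v_t$ are then $L^6$-close to $v^*$ and $v_t^*$, whose tails are controlled by \eqref{mom}. These properties persist for any $v$ of band $\Omega$ that is sufficiently $L^2$-close to $\chi(D)v^*$. It therefore suffices to approximate $\chi(D)v^*$ in $L^2(d\mathbb P)$ by rules that satisfy (i) and (ii).

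For the linear part, we mollify $\Theta$ in \eqref{gformula} and set $S=1-\chi+\chi\cdot(2g-1)$ for $\omega>0$. Since $|(\Lambda_\delta-\lambda V)R_0|\le1$, the first bound in (i) holds. On $I$, we have $S=1+O(\lambda)$ and
\[
|S|^2=1-4\lambda^2k^{-1}\Im\Theta+O(\lambda^3),
\]
as required in (ii).

For the nonlinear part, fix $\chi_I\in\Test(0,\infty)$ with $0\le\chi_I\le1$ and $\chi_I=1$ near $I$, and write
\[
v^\perp=-\lambda(\chi_I\Lambda^{-1})(D)\,\wick{|u|^2u}+Y.
\]
By Lemma~\ref{l:resp}, $\rho[Y]\le\Phi$ for some positive continuous function $\Phi$ on $\R\setminus\{0\}$ with $k\Phi\lesssim A\<\omega\>^{-4}e_\lambda$ on $(0,\infty)$ and $\Phi=o(\lambda^2)$ on $I$. We approximate $Y$ in $L^2(d\mathbb P)$ by a finite sum $Y_1$ of Wick products of the allowed type; then $\rho[Y_1]$ is continuous. Choose a smooth function $0\le\zeta\le1$ that, on $\supp\chi$, equals $1$ where $\rho[Y_1]\le4\Phi$ and vanishes where $\rho[Y_1]\ge5\Phi$. Where $\zeta\ne1$, we have $\rho[Y_1]\le4\rho[Y-Y_1]$. Thus $(\chi\zeta)(D)Y_1$ approximates $\chi(D)Y$ and has spectral density at most $5\Phi$. Using it in place of $\chi(D)Y$ gives the claims about $\beta$.
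\end{proof}

\section{Propagation of Gaussianity}\label{s:gauss}

In this section, $\lambda$ is fixed, limits are taken as $N\to\infty$, and bounds are uniform in $N$.

\subsection{Tensors}
Let $\mathfrak h$ be the complexified Hilbert space underlying the Gaussians $\Re\xi_k$, $\Im\xi_k$. We write $\mc I(x)$ for the multiple Wiener integral of a tensor $x\in\mathfrak h^{\otimes d}$. Each $B\subseteq\{1,\dots,d\}$ allows us to view $x$ as an operator $x_B\colon\mathfrak h^{\otimes B}\to\mathfrak h^{\otimes B^c}$.

A bounded sequence of tensors is \emph{diffuse} if $\|x_B\|_{\rm op}\to0$ whenever $B$ and $B^c$ are both nonempty. All nontrivial self-contractions of such a sequence vanish in the limit. The fourth moment theorem \cite{NP,PT} then gives the following: finitely many integrals of diffuse tensors of fixed degrees, whose covariances converge, converge jointly to a Gaussian vector. By hypercontractivity, their moments converge too.

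A family $x(t)$ is \emph{tame} if
\[
\sup_t\|x(t)\|\lesssim1\qquad\text{and}\qquad\Bigl\|\int_\R x_B(t)^*x_B(t)\,dt\Bigr\|_{\rm op}\lesssim1\quad\text{for all $B\ne\emptyset$.}
\]
Tameness is preserved by tensor products: use the integral bound for one factor that meets $B$ and the supremum bound for the others. It is also preserved by operators acting in $t$ that are bounded from $L^2$ to $L^2\cap L^\infty$. A \emph{field} is a finite sum of processes $\mc I(x(t))$. We call it tame or diffuse if its tensors are, the latter uniformly in $t$.

\begin{lem}\label{l:tensor}
Let $x^1(t),\dots,x^r(t)$ be tame and diffuse, with $r\ge2$, and let $z(t)$ be their tensor product.
\begin{enumerate}
\item[(a)] Up to $o(1)$ in $L^2(d\mathbb P)$, the variable $\mc I(z(t))$ is the Wick (Hermite) product of the variables $\mc I(x^i(t))$, formed using their covariances.
\item[(b)] If $\|c\|_{L^2}\lesssim1$ and $c\to0$ in $L^2+L^\infty$, then $\int c(t)z(t)\,dt$ is diffuse.
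\end{enumerate}
\end{lem}

\begin{proof}
For (a), expand $\mc I(x^1)\,\mc I(x^2\otimes\dots\otimes x^r)$ by the product formula. A contraction of $x^1$ with $x^i$ that fails to exhaust both tensors is $o(1)$, because one of them is diffuse. The remaining terms form the recursion that defines Wick products.

For (b), suppose first that $B$ splits the indices of some factor. Then $z_B=x_{B_1}\otimes y_{B_2}$ with $\sup_t\|x_{B_1}\|_{\rm op}\to0$. Transposing if necessary, we may assume that $B_2\ne\emptyset$. For a unit vector $a$,
\[
\Bigl\|\int c\,z_Ba\,dt\Bigr\|\le\|c\|_{L^2}\sup_t\|x_{B_1}\|_{\rm op}\Bigl\|\int y_{B_2}^*y_{B_2}\,dt\Bigr\|_{\rm op}^{\frac12}\to0.
\]
If $B$ splits no factor, then the matrix elements of $z_B$ have the form $\<y(t),a\>\<y'(t),a'\>$ with $y$ and $y'$ tame. Such functions are bounded in $L^1\cap L^2$, which proves the claim.
\end{proof}

\subsection{The approximate solution}
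For $a\in\Test(\R\times(0,\infty))$ and $\ell\in\R$, let $\Op(a,\ell)$ be the operator on $L^2(\R_t)$ with kernel
\[
\int e^{-i\omega(t-t')+iN\ell\sqrt\omega}\,a(t/N,\omega)\,\tfrac{d\omega}{2\pi}.
\]
If $\ell\ne0$, this kernel is $O(N^{-1/2})$ by stationary phase. The semiclassical calculus and Egorov's theorem, with parameter $1/N$ (see \cite{Zw}), show that these operators are uniformly bounded and that
\eq{calc}{\begin{aligned}
\Op(a,\ell)\Op(a',\ell')&=\Op\bigl(a(\tau,\omega)\,a'(\tau-\tfrac\ell{2k},\omega),\,\ell+\ell'\bigr)+O(N^{-1}),\\
\Op(a,\ell)^*&=\Op\bigl(\bar a(\tau+\tfrac\ell{2k},\omega),\,-\ell\bigr)+O(N^{-1}).
\end{aligned}}
The errors are measured from $L^2$ to any $H^m$. Smooth cutoffs in $\tau$ or $\omega$ compose in the same way, with $\ell=0$. We call a bounded sequence of operators \emph{negligible} if their Hilbert--Schmidt norms are $o(\sqrt N)$. These form an ideal, which contains the errors in \eqref{calc}.

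Fix an even function $0\le f_0^\natural\in\Test(\R\setminus\{0\})$. Let $\psi_0^\natural$ be the corresponding data \eqref{data}, and let $u^\natural$ be the traces of its free evolution. Fix also $\Omega$, and divide the half-line $\tau\ge0$ into \emph{slabs} of length $\ell_0/(4\sqrt\Omega)$.

A \emph{piece} consists of an atom $j$, a rule of band $\Omega$, and a smooth function $0\le\theta(\tau)\le1$ with support in the interior of a slab. A \emph{schedule} is a finite collection of pieces, in which those at a common atom have disjoint supports. For each piece, choose a cutoff $\theta^+$ that equals $1$ near $\supp\theta$, retaining these support properties.

Let $Z$ be the field obtained by applying the rule of a piece to $\theta^+(t/N)u_j(t)$, with Wick products interpreted as tensor products. Here $u_j$ is defined by
\eq{udef}{u_j=u_j^\natural+\sum_{(l,m)\ne(j,0)}\ \sum_{\text{pieces at }l}e^{i\alpha m}\Op\bigl(\theta(\tau-\tfrac\ell{2k})\chi_+(\omega),\ell\bigr)Z,}
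where $\ell=|x_j-x_l-m|$ and $\chi_+\in\Test(0,2\Omega)$ equals $1$ on $[\Omega^{-1},\Omega]$. The sum is locally finite. The definition is not circular, because each delay $\ell/2k$ exceeds the length of a slab. We also set
\[
v_j=\sum_{\text{pieces at }j}\theta(t/N)Z,\qquad h_j^\natural=-\lambda^{-1}\sum_{\text{pieces at }j}\theta(t/N)\Lambda(D)Z.
\]

The statistics of these fields are described by the following \emph{ray model}. Fix $k>0$. Let $a_\pm(\tau,x)$ take values in a nonseparable Hilbert space, satisfy $a_\pm(\tau,x+1)=e^{i\alpha}a_\pm(\tau,x)$, and be transported with velocities $\pm2k$. The initial vectors $a_\pm(0,x)$, $x\in[0,1)$, are mutually orthogonal and have squared norm $f_0^\natural(k)$. On crossing $x_j$ at time $\tau$, both $a_+$ and $a_-$ are increased by
\eq{kick}{\tfrac12(S_j-1)(a_++a_-)+\sqrt{\beta_j/2}\ \mathbf n_j(\tau).}
The vectors $\mathbf n_j(\tau)$ are orthonormal and orthogonal to the initial vectors. In terms of the incoming values at $x_j$, we define
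\[
U_j(\tau,\omega)=(2k)^{-1/2}(a_++a_-),\qquad\sigma_j(\tau,\omega)=\|U_j(\tau,\omega)\|^2.
\]
On the support of a piece at $j$, we take $S_j=1+\theta\cdot(S-1)$ and $\beta_j=\theta^2\beta$, where $\beta$ is computed from the incident density $\sigma_j(\tau)$. Elsewhere, $S_j=1$ and $\beta_j=0$.

The rational independence of the gaps enters through the identity
\eq{orth}{\<U_j(\tau,\omega),U_l(\tau,\omega)\>=0\quad\text{for $j\ne l$.}}
Indeed, a basis vector can appear in both only if there are two paths of equal length that lead from a common atom to $j$ and to $l$. These paths traverse each gap equally often. Counting traversals modulo two, we see that they have the same endpoint.

\begin{prop}\label{p:gauss}
The functions $\sigma_j$ are smooth, with $\omega$-support in a fixed compact subset of $(0,\infty)$. In each bounded range of $\tau$, one can discard a set of times $t$ of measure $o(N)$ so that the following holds for the remaining times.

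If $t_N/N\to\tau$, then the finite-dimensional distributions and moments of $u_j(t_N+\cdot)$ converge to those of the stationary Gaussian process with density $\sigma_j(\tau)$. If $\tau$ lies in the support of a piece at $j$, then $Z(t_N+\cdot)$ converges jointly to the output of its rule. The limits at two different values of $\tau$ are independent.
\end{prop}

\begin{proof}
We say that a family of fields $X$ is \emph{modeled} by vector-valued functions $\mathbf X(\tau,\omega)$ if the following holds for any two of its members and any $a,a'\in\Test(\R\times(0,\infty))$. Up to a negligible error, the covariance operator of $\Op(a,0)X$ and $\Op(a',0)X'$ is a finite sum $\sum_\ell\Op(c_\ell,\ell)$, with smooth symbols
\[
c_\ell(\tau,\omega)=\bigl\<(a\mathbf X)(\tau,\omega),(a'\mathbf X')(\tau-\tfrac\ell{2k},\omega)\bigr\>.
\]
By \eqref{calc}, we may then add $\Op(a,\ell)X$ to the family, modeled by $a(\tau,\omega)\mathbf X(\tau-\frac\ell{2k},\omega)$. Pseudo-covariances of $u_j$ and $Z$ vanish by phase invariance.

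Poisson summation gives
\[
\E\,u_j^\natural(t)\overline{u_l^\natural(t')}=\sum_me^{i\alpha m}\int_\R f_0^\natural(k)e^{ikN(x_j-x_l-m)-ik^2(t-t')}\,\tfrac{dk}{2\pi}.
\]
For bounded $\tau$ and $\tau'$, all but finitely many of these terms sum to $O(N^{-\infty})$. Thus $u_j^\natural$ is tame after a cutoff in $\tau$, and it is modeled by the functions $U_j$ of the empty schedule. Having degree one, it is diffuse.

We now argue by induction over the slabs. Write $Z^\perp$ for the nonlinear part of $Z$. The hypothesis is that the $u_j$, defined using the pieces in earlier slabs, are tame and diffuse after any cutoff in $\tau$, and that they are modeled by $U_j$, jointly with $u^\natural$ and the earlier $Z^\perp$. We add the pieces in the next slab.

The new fields $Z$ are tame. By \eqref{calc}, the new $u_j$ is a locally finite sum of terms of degree one and terms $(\Op(a,\ell)+O(N^{-1}))Z^\perp$ with $\ell>0$. So it is tame, and it is diffuse by Lemma~\ref{l:tensor}(b).

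We turn to covariances. Let $z$ be one of the Wick products in a new piece, and let $z'$ be a Wick product in any piece constructed so far. Put $C(t,t')=\E\,z(t)\overline{z'(t')}$. By tameness, $\|C(t,\cdot)\|_{L^2}\lesssim1$. By Lemma~\ref{l:tensor}(a) and the fourth moment theorem, $C$ is given up to a uniform $o(1)$ by Wick's formula, in terms of the covariances between the factors of $z$ and those of $z'$.

These covariances are known from the induction hypothesis. Their negligible parts have rows that are $o(1)$ in $L^2$, for $t$ outside a set of measure $o(N)$. Being band-limited, these rows are also $o(1)$ in $L^\infty$. The terms with $\ell\ne0$ are $O(N^{-1/2})$. The term with $\ell=0$ decays rapidly in $t-t'$. It is absent unless $z$ and $z'$ come from the same piece, by \eqref{orth} and the disjointness of supports. Thus, for the remaining $t$,
\eq{Cunif}{\|C(t,\cdot)-C_0(t,\cdot)\|_{L^\infty}\to0.}
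Here $C_0$ is the stationary covariance computed from the density $(\theta^+)^2\sigma_j$ at $\tau=t/N$ if the two pieces coincide, and $C_0=0$ if they do not.

We must upgrade \eqref{Cunif} to convergence in $L^2$. Let $L\to\infty$ slowly, and put $c(t')=C(t,t')1_{|t-t'|>L}$. Then $c$ is bounded in $L^2$ and tends to zero uniformly. By Lemma~\ref{l:tensor}(b), the variable $Y=\int c\,z'\,dt'$ is diffuse, and so it is asymptotically jointly Gaussian with the factors of $z(t)$. A Wick product of degree at least two is orthogonal to such a variable. Hence
\[
\int_{|t-t'|>L}|C(t,t')|^2\,dt'=\E\,z(t)\overline Y\to0.
\]
It follows that $C-C_0$ is negligible. The same argument shows that the covariance of $z$ with a cutoff of $u_l^\natural$ is negligible, since in this case $Y$ is Gaussian for every $c$.

Therefore the new $Z^\perp$ is modeled by a multiple of $\mathbf n_j(\tau)$, which equals $\sqrt{\beta/4k}\,\mathbf n_j(\tau)$ on $\supp\theta$. Comparing \eqref{udef} with \eqref{kick}, we see that the new $u_j$ is modeled by $U_j$. This completes the induction.

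In particular, $\sigma_j$ is a symbol $c_0$, and so is smooth. The remaining assertions follow from the fourth moment theorem, Lemma~\ref{l:tensor}(a), and the description of covariances that led to \eqref{Cunif}.
\end{proof}

The moments of $u_j$, $Z$, and their $t$-derivatives are bounded by polynomials in $\tau$, uniformly in $N$. This is because \eqref{udef} contains $O(1+\tau)$ nonzero terms, each with kernel rows that are uniformly bounded in $L^2$. Thus Proposition~\ref{p:gauss} extends to derivatives, to convolutions with Schwartz functions, and to $\varrho*T_R(Z)$. It may also be used inside $\E\av{\,\cdot\,}$, by dominated convergence.

\begin{lem}\label{l:trace}
Let $\Psi^\natural$ solve \eqref{lin} with data $\psi_0^\natural$ and sources $h^\natural$, and let $q^\natural$ be its traces. Then $\E\av{|\p_t^i(q^\natural-u-v)|^2}\to0$ for all $i\ge0$ and $\gamma\ge1$.
\end{lem}

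\begin{proof}
By \eqref{images}, $q^\natural-u^\natural$ is a sum of terms $e^{i\alpha m}e^{-N\ell\Lambda}\Lambda^{-1}[\theta\,\Lambda(D)Z]$. The Fourier transform of $\theta\,\Lambda(D)Z$ is rapidly decreasing in $N\<\omega\>$ outside $\{\frac1{2\Omega}\le|\omega|\le2\Omega\}$. If $\ell>0$, then $e^{-N\ell\Lambda}$ is exponentially small on the negative half of this set. So, by \eqref{calc}, each term differs by $o(1)$ from the corresponding term of $v$ (if $\ell=0$) or of \eqref{udef} (if $\ell>0$).

The tails of both series are small, uniformly in $N$. For the first, we use that $|e^{-N\ell\Lambda(\omega+i\gamma/N)}|\le e^{-c\ell/\<\omega\>^{1/2}}\lesssim\<\omega\>\ell^{-2}$. For the second, we use that the term with length $\ell$ is supported where $\tau\gtrsim\ell$.
\end{proof}

\section{From rays to the kinetic equation}\label{s:rays}

We may assume that $f_0\ne0$. By the local theory, $f$ extends to $[0,T']$ for some $T'>T$. Put
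\[
\tau_*=\frac{\pi^2T'}{2n\lambda^2},\qquad f^*(\tau)=f\bigl(2n\lambda^2\tau/\pi^2\bigr),\qquad\sigma^*(\tau,\omega)=\nu(\omega)f^*(\tau,\sqrt\omega).
\]
With $\fa^*=\fa[\sigma^*]$ and $\fb^*=\fb[\sigma^*]$, equation \eqref{WKE2} becomes
\eq{WKE3}{\p_\tau f^*=8n\lambda^2(\fb^*-\fa^*f^*).}
Given a schedule, let $\mc G$ be the set of $\tau\in[0,\tau_*]$ at which some atom has no piece with $\theta(\tau)=1$.

\begin{prop}\label{p:rays}
There are constants $M$ and $A_1$, depending only on $f$, with the following property. Given $\eta_0>0$ and a compact set $I_0\subset(0,\infty)$, let $\lambda$ be sufficiently small. Then, for any $\gamma\ge1$ and $0<\eps\le1$, there are an $f_0^\natural$ and a schedule supported in $[0,\tau_*]$ such that:
\begin{enumerate}
\item[(a)] $\int\<k\>^4\bigl(\sqrt{f_0}-(f_0^\natural)^{1/2}\bigr)^2dk\le\eps^2$ and $|\mc G|\le\eps$.
\item[(b)] $\sigma_j(\tau)\le A_1\nu\<\omega\>^{-4}$ for all $\tau\ge0$, and $\|\sigma_j(\tau)-\sigma^*(\tau)\|_*\le\eta_0$ for $\tau\le\tau_*$.
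\item[(c)] On the support of each piece, its rule satisfies \textup{(i)--(iv)} of Proposition~\ref{p:atom}, with doubled constants, for the density $\sigma_j(\tau)$ and the given $\gamma$. Here $I\supseteq I_0$ and $\eta\le\eta_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $M$ so that $\|\sigma^*\|_*\le M/2$ and $\int\sigma^*\ge2/M$. We may assume that $\eta_0\le1$ is so small that the second bound in (b) implies the last two conditions in \eqref{adm}. Choose $A_0\ge1$ with $f\le\frac12A_0\<k^2\>^{-4}$ on $[0,T']$, and set
\[
A(\tau)=A_0e^{C_1\lambda^2\tau},\qquad A_1=A(\tau_*).
\]
The constant $C_1=C_1(M)$ is fixed below; note that $A_1$ does not depend on $\lambda$. We will then choose $I$, an integer $J$, $\eta$, and $\lambda$, in this order. Finally, we take $f_0^\natural\le f_0$ satisfying (a), with $f_0-f_0^\natural\le\lambda$ when $k^2\in I$.

We build the schedule one slab at a time, with $\Omega$ given by Proposition~\ref{p:atom}. The pieces in earlier slabs determine $\sigma_j$ on the closure of the current slab. Suppose we know that, on this slab,
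\eq{boot}{\sigma_j(\tau)\le A(\tau)\nu\<\omega\>^{-4},\qquad d(\tau):=\sup_{\tau'\le\tau}\max_j\|\sigma_j(\tau')-\sigma^*(\tau')\|_*\le\eta_0.}
Then Proposition~\ref{p:atom} supplies a rule for each $j$ and $\tau$. For a fixed rule, the quantities in (i)--(iv) are continuous in $\tau$, so the bounds persist nearby with doubled constants. By compactness, finitely many rules suffice. We give them cutoffs $\theta$ with disjoint supports, so that $\mc G$ has as small a measure in this slab as we please.

It remains to deduce \eqref{boot} from the properties of the earlier pieces. Fix $k$, and let $\Gamma(\tau)$ be the Gram matrix of the vectors carried by the rays. We regard it as an operator on $\ell^2(\{\pm\}\times[0,1))$, labeling each ray by its direction and starting point. Each crossing involves two rays. By \eqref{kick}, it acts on $\Gamma$ by
\eq{cross}{\Gamma\mapsto\bigl(1+(S_j-1)P\bigr)\Gamma\bigl(1+(S_j-1)P\bigr)^*+\beta_jP,}
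where $P$ is the orthogonal projection onto the unit vector that represents $(a_++a_-)/\sqrt2$. The quadratic form of the incoming $\Gamma$ at this vector equals $k\sigma_j$. In a time interval of length $\tau_k=\ell_0/2k$, each ray has at most one crossing, so the corresponding projections are mutually orthogonal.

\emph{The upper bound.} We claim that $\|\Gamma(\tau)\|\le A(\tau)\<\omega\>^{-4}$. Suppose that this is known up to time $\tau-\tau_k$. Then (i) and \eqref{cross} give
\[
\<\omega\>^4\|\Gamma(\tau)\|\le\tfrac12A_0+Ce_\lambda\sum_{i\ge0}A(\tau-i\tau_k)\le A(\tau)\Bigl[\tfrac12+Ce_\lambda+\frac{Ce_\lambda}{C_1\lambda^2\tau_k}\Bigr],
\]
with $C=C(M)$. As $e_\lambda\le\min\{\lambda,\lambda^2/k\}$, the bracket is at most $1$ if $C_1$ is large and $\lambda$ is small. This proves the first part of \eqref{boot}. It also gives the bound in (b) for $\tau\ge\tau_*$, since $\Gamma$ is then constant.

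\emph{Comparison with $f^*$.} Let $k^2\in I$. At times in $\mc G$, and at all times after the earlier slabs, we temporarily replace $S_j$ and $\beta_j$ by $(1-8\lambda^2\fa^*/k)^{1/2}$ and $8\lambda^2\fb^*/k$. All other coefficients are left unchanged.

Consider $J$ consecutive revolutions, which take time $J/2k$. By (ii), each matrix $1+(S_j-1)P$ is the product of a unitary $1+O(\lambda)$ and $1+(|S_j|-1)P=1+O(\lambda^2)$. So, up to conjugation by a unitary operator, $\Gamma$ changes over this time by
\eq{incr}{\sum_{\rm crossings}\bigl[(|S_j|-1)(P\Gamma+\Gamma P)+\beta_jP\bigr]+O_{I,J}\bigl(\lambda^3(1+\|\Gamma\|)\bigr).}
Each ray has $nJ$ crossings, so the diagonal entries of $\sum P$ equal $nJ/2$. At a given atom, a ray meets the same partner in every revolution. From one meeting to the next, the off-diagonal entry of $P$ is multiplied by $e^{\pm2i\alpha}$. Summing the geometric series, we find that
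\eq{sumP}{\Bigl\|\sum_{\rm crossings}P-\tfrac{nJ}2\Bigr\|\le\frac n{|\sin\alpha|}.}

Write $\Gamma=f^*+\Delta$; unitary conjugation does not affect $\|\Delta\|$. By (ii), \eqref{lip}, and \eqref{sumP}, the expression \eqref{incr} equals
\[
\tfrac J{2k}\,8n\lambda^2\Bigl[\fb^*-\fa^*f^*+O\bigl(\|\Delta\|+\<\omega\>^{-2}d\bigr)+O_I(\eta+J^{-1})+o(1)\Bigr].
\]
Here the first implicit constant is independent of $I$, and $o(1)$ refers to $\lambda\to0$. The main term matches \eqref{WKE3}. As $\lambda^2\tau_*\lesssim1$, Gronwall's inequality gives
\eq{Delta}{\|\Delta(\tau)\|\lesssim\<\omega\>^{-2}\lambda^2\int_0^\tau d(\tau')\,d\tau'+O_I(\eta+J^{-1})+o(1).}

We now undo the modification. The value $\sigma_j(\tau,k^2)$ depends only on the coefficients at the times $\tau-\ell/2k$, where $\ell$ ranges over the finitely many path lengths in $[\ell_0,2k\tau]$. These times precede the current slab. For fixed $\tau$, none of them lies in $\mc G$ unless $k^2$ belongs to a subset of $I$ of measure $\lesssim_{\lambda,I}|\mc G|$. On the rest of $I$, the modification has no effect, and so $|\sigma_j-\sigma^*|\le\nu\|\Delta\|$. On the exceptional subset, and outside $I$, we use the upper bound. Taking $|\mc G|$ small enough and noting that $\|\nu\<\omega\>^{-2}\|_*<\infty$, we obtain
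\[
d(\tau)\lesssim\lambda^2\int_0^\tau d(\tau')\,d\tau'+A_1\bigl\|\nu\<\omega\>^{-4}1_{I^c}\bigr\|_*+O_I(\eta+J^{-1})+o(1).
\]
We choose $I$ large, then $J$ large and $\eta$ small, and then $\lambda$ small. Gronwall's inequality now gives $d\le\eta_0$, which completes the induction.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

Both \eqref{NLS} and \eqref{WKE} conserve mass, so the case $\phi=1$ follows from the law of large numbers. By positivity and approximation, it then suffices to treat $\phi=\varphi^2$ with $\varphi\in\Test(0,\infty)$ real. Fix $\eta_0>0$, take $I_0=\supp\varphi$, and let $\lambda$ be as small as Proposition~\ref{p:rays} requires. For parameters $\gamma$ and $\eps$ to be chosen shortly, we use the schedule that it provides. Put $\tau_T=\tau_*T/T'<\tau_*$.

We first show that $\psi$ is close to the function $\Psi^\natural$ of Lemma~\ref{l:trace}. We apply Proposition~\ref{p:stab} with
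\[
y=(u^0-u^\natural)+u+\tilde v,\qquad\tilde v_j=\sum_{\text{pieces at }j}\theta(t/N)\,\varrho*T_R(Z).
\]
The corresponding sources are $h=h^\natural-\lambda^{-1}\bL e$, where $e=u+\tilde v-q^\natural$. By (iii), Proposition~\ref{p:gauss}, and Lemmas~\ref{l:trace} and~\ref{l:DN},
\eq{e}{\limsup_{N\to\infty}\E\av{|e|^2+|\bL e|^2+|\p_t\bL e|^2}\lesssim\eps^2.}

By (a), the Gaussian process $u^0-u^\natural$ and its derivative have limiting variances $O(\eps^2)$. We evaluate the limiting moments of $F(y)-h^\natural$ and its derivative using Proposition~\ref{p:gauss}. For $\tau\in[0,\tau_*]\setminus\mc G$, both are $O_\lambda(\eps)$ in $L^2(d\mathbb P)$, by (iii). For all other $\tau$, they are $O_\lambda(1)$, by (iii), (iv), and (b). Thus
\[
\limsup_{N\to\infty}\E\av{|r|^{4/3}+|r_t|^{4/3}}\lesssim_\lambda\eps+e^{-2\gamma\tau_*}.
\]
Similarly, (iv) and the Gaussian tails of the other two summands of $y$ give
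\[
\limsup_{N\to\infty}\E\av{(\Xi(y)-c_0)_+^4}\lesssim_\lambda\eps+\exp(-c\gamma^{8/7}).
\]

The difference $\Psi-\Psi^\natural$ is the sum of the free evolution of $\psi_0-\psi_0^\natural$ and a solution of \eqref{lin} with zero data and traces $e$. It is controlled by (a), \eqref{mass}, and \eqref{e}. Combining this with Proposition~\ref{p:stab}, we obtain
\[
\limsup_{N\to\infty}\ \sup_{t\le N\tau_T}\tfrac1N\E\|\psi(t)-\Psi^\natural(t)\|_{L^2}^2\lesssim_\lambda e^{2\gamma\tau_T}\bigl[\eps+e^{-2\gamma\tau_*}+\exp(-c\gamma^{8/7})\bigr].
\]
The constants do not depend on $\gamma$ or $\eps$. We choose $\gamma$ large, and then $\eps$ small, so that the left-hand side is at most $\eta_0^2$.

It remains to compute the spectrum of $\Psi^\natural$, which we extend freely to $t<0$. Write $\varphi(\omega)=\int\kappa(t')e^{i\omega t'}dt'$. Then
\[
\varphi(-\p_x^2)\Psi^\natural(t)-\varphi(D)\Psi^\natural(t)=\int\kappa(t')\bigl[e^{-it'\p_x^2}\Psi^\natural(t)-\Psi^\natural(t-t')\bigr]dt'.
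\]
By Duhamel's formula and one integration by parts in time, the $k$th Fourier coefficient of the bracket is $O(N^{-1/2}\<k\>^{-2}\<t'\>)$ in $L^2(d\mathbb P)$. So this difference has mass $O(1)$ and may be ignored.

The function $\varphi(D)\Psi^\natural$ solves \eqref{lin} with sources $\varphi(D)h^\natural$. By \eqref{mass}, its mass has derivative
\[
4\lambda\Im\bigl(\varphi(D)h^\natural\cdot\overline{\varphi(D)q^\natural}\bigr).
\]
We replace $q^\natural$ by $u+v$ using Lemma~\ref{l:trace}, and apply Proposition~\ref{p:gauss}. In the stationary limit, $\lambda h_j^\natural=ikv_j$ at positive frequencies. The spectral density of the flux $4\lambda\Im(h_j^\natural\overline{q_j^\natural})$ is therefore
\[
4k\Bigl[\Re\tfrac{S_j-1}2+\bigl|\tfrac{S_j-1}2\bigr|^2\Bigr]\sigma_j+\beta_j=(|S_j|^2-1)k\sigma_j+\beta_j.
\]
Distinct values of $\tau$ are asymptotically independent, so the time integral concentrates at its mean. Hence, in $L^1(d\mathbb P)$ and uniformly for $\tau\le\tau_T$,
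\begin{align*}
\frac{2\pi}N\bigl\|\varphi(-\p_x^2)\Psi^\natural(N\tau)\bigr\|_{L^2}^2\longrightarrow{}&\int_\R\phi(k^2)f_0^\natural(k)\,dk\\
&+\sum_j\int_0^\tau\!\!\int_0^\infty\phi(\omega)\bigl[(|S_j|^2-1)k\sigma_j+\beta_j\bigr]\,d\omega\,d\tau'.
\end{align*}

For $\tau'\notin\mc G$, it follows from (ii), (b), and \eqref{lip} that the inner integral equals
\[
8\lambda^2\int_\R\phi(k^2)(\fb^*-\fa^*f^*)\,dk+O_\phi(\lambda^2\eta_0).
\]
The set $\mc G$ and the difference $f_0-f_0^\natural$ contribute $O_\phi(\eps)$, and we may assume that $\eps\le\eta_0$. By \eqref{WKE3}, the limit above is thus
\[
\int_\R\phi(k^2)f^*(\tau,k)\,dk+O_\phi(\eta_0).
\]
The implicit constant does not depend on $\lambda$. As $\eta_0>0$ was arbitrary, the theorem follows.\qed

\end{document}
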